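\documentclass{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Fil}{\operatorname{Fil}}
\newcommand{\gr}{\operatorname{gr}}

\title{The growth of the homotopy groups of a fixed sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 55Q40; Secondary 55P65, 55Q51}
\keywords{Homotopy groups of spheres, local hyperbolicity, Goodwillie calculus}

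\begin{document}

\begin{abstract}
We show that for every odd prime $p$ and every $n \geq 2$, the number of $p$-torsion summands in the first $N$ homotopy groups of $S^n$ is $\exp(\Theta(\log^3 N))$. The upper bound is due to Burklund and Senger, and we prove the lower bound. The same growth rate follows, at almost all primes, for every rationally elliptic finite complex which is not rationally contractible.
\end{abstract}

\maketitle

\section{Introduction}

How quickly do the homotopy groups of a finite complex grow? For the free parts, the answer is the dichotomy between rationally elliptic and rationally hyperbolic spaces. For the torsion parts, the quantity to be estimated is the following.

\begin{definition} Let $Y$ be a simply connected space of finite type, and let $p$ be prime. Write $t_p(Y;i)$ for the number of summands of $p$-power order in a primary cyclic decomposition of $\pi_i(Y)$, and set $$T_p(Y;N) = \sum_{i \leq N} t_p(Y;i).$$ \end{definition}

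Huang and Wu \cite{HW} call $Y$ \emph{$p$-hyperbolic} if $T_p(Y;N)$ grows exponentially. Their work and that of Boyde \cite{Boy21} provides many examples, including Moore spaces and a large class of suspensions. These arguments spread a few known classes over a free Lie algebra of exponential size. They give no information about a single sphere, a case raised in both papers.

For spheres, Henn \cite{Hen} and Boyde \cite{Boy20} proved exponential upper bounds. Burklund and Senger \cite[Appendix A]{Bur} then showed that
\begin{equation} \label{upper} \ln T_p(S^n;N) = O(\ln^3 N), \end{equation}
so spheres are not $p$-hyperbolic. The familiar lower bounds are far smaller. The $v_1$-periodic families \cite{Tho} contribute linearly many summands, as does the nonvanishing of $\pi_i(S^2)$ for all $i \geq 2$ \cite{IMW}. To our knowledge no superpolynomial lower bound was known for any $S^n$. Our main result closes this gap at odd primes.

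\begin{theorem} \label{main} Let $p$ be an odd prime and let $n \geq 2$. Then $$\liminf_{N \to \infty} \ \frac{1}{(\log_p N)^3} \, \log_p \Big( \sum_{N/2 \leq i \leq N} t_p(S^n;i) \Big) \geq \frac{1}{48}.$$ \end{theorem}

Together with (\ref{upper}), this determines the order of growth.

\begin{corollary} \label{sharp} Let $p$ be an odd prime and let $n \geq 2$. There are constants $c, C>0$ such that, for all large $N$, $$\exp(c \ln^3 N) \leq T_p(S^n;N) \leq \exp(C \ln^3 N).$$ In particular, the number of generators of $\bigoplus_{i \leq N} \pi_i(S^n)$ grows faster than every polynomial. \qed \end{corollary}

Burklund \cite{Bur} conjectured this rate of growth for the stable stems. He derived it from conjectures of Mahowald, Ravenel and Shick \cite{MRS} on the telescopic homotopy of certain Thom spectra $y(h)$. We borrow his idea of playing the large homotopy of $y(h)$ against its small number of cells. A stable estimate does not by itself say anything about $S^n$, which has only finitely many stable stems, and our argument does not depend on any conjecture.

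The proof has two halves. The stable half produces about $p^{h^3/6}$ classes in $\pi_*(y(h))$, in degrees up to $p^{2h}$. These remain independent after multiplication by any class which is visible to the Morava $K$-theory $K(h)$ and lives on a complex of dimension not much more than $p^h$. The unstable half constructs one such class on an iterated loop space of $S^n$. This class comes from layer $p^h$ of the Goodwillie tower, and the main difficulty is to keep its dimension small. Here we build on Arone and Mahowald's analysis of the tower \cite{AM}. We detect the class by a finite, unlocalized analogue of the comparison map of Behrens and Rezk \cite{BR}.

We do not treat $p=2$: the numerical estimates in Lemmas \ref{seed} and \ref{top} and Proposition \ref{unstable} all need $p$ to be odd. We also do not claim that $1/48$ is optimal.

The paper is arranged as follows. Section \ref{AppSection} gives applications, and Section \ref{PreSection} fixes notation. Sections \ref{ySection} and \ref{DetectSection} form the stable half of the argument, and Sections \ref{SeedSection}, \ref{TowerSection} and \ref{LiftSection} form the unstable half. Section \ref{ProofSection} combines them to prove Theorem \ref{main}.

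\section{Applications} \label{AppSection}

\subsection{Rationally elliptic spaces}

At large primes, spheres govern the elliptic side of the rational dichotomy.

\begin{corollary} Let $Y$ be a simply connected, rationally elliptic finite complex which is not rationally contractible. Then $\ln T_p(Y;N) = \Theta(\ln^3 N)$ for all but finitely many primes $p$. \end{corollary}

\begin{proof} McGibbon and Wilkerson \cite{MW} show that, at almost all primes, $\Omega Y$ is a finite product of odd spheres and loop spaces of odd spheres. The factors cannot all be circles, since then $H^*(Y;\mathbb{Q})$ would be a polynomial algebra. Now apply Corollary \ref{sharp} to the factors which are not circles. \end{proof}

\subsection{Examples at all odd primes}

\begin{example} Boyde \cite[Section 2.1]{Boy21} observes that products of two spheres are among the highly connected manifolds which his methods leave undecided. Corollary \ref{sharp} gives $\ln T_p(Y;N) = \Theta(\ln^3 N)$ whenever $Y$ is a finite product of simply connected spheres and $p$ is odd. The same holds for $\mathbb{C}P^m$ and $\mathbb{H}P^m$, whose loop spaces are $S^1 \times \Omega S^{2m+1}$ and $S^3 \times \Omega S^{4m+3}$. \end{example}

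\begin{example} For $p$ odd, Selick \cite{Sel} proved that $p$ annihilates the $p$-torsion in $\pi_*(S^3)$. Hence, for $S^2$ and $S^3$, the number of summands isomorphic to $\mathbb{Z}/p$ in degrees up to $N$ is $\exp(\Theta(\ln^3 N))$. \end{example}

\section{Common preamble} \label{PreSection}

Fix an odd prime $p$. Spectra and simply connected spaces are localized at $p$, except for the base spaces of Thom spectra. Homology has $\Fp$ coefficients. Serre's splitting $\Omega S^{2m} \simeq S^{2m-1} \times \Omega S^{4m-1}$ reduces Theorem \ref{main} to odd spheres, so we fix an odd $n \geq 3$.

Throughout, $h$ is a sufficiently large integer, and $$q = p^h, \qquad d = 2q-2, \qquad g = \lceil \sqrt{h} \rceil, \qquad H = h+g.$$ Constants implicit in $O(-)$ depend only on $p$ and $n$.

We write $\Sph$ for the sphere spectrum and $Z^\vee$ for the dual of $Z$. Bounded below spectra of finite type, and simply connected spaces of finite type, are given minimal cell structures, with one cell for each element of a basis of homology. The \emph{rank} of a finitely generated $\mathbb{Z}_{(p)}$-module is its least number of generators. Rank is subadditive in extensions and does not increase on passing to subquotients. The cell filtration of $Z$ therefore gives
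\begin{equation} \label{cells} \rank \pi_m(Z \wedge Y) \leq \sum_e \dim H_e(Z) \cdot \rank \pi_{m-e}(Y) \end{equation}
for bounded below spectra $Y$ and $Z$ of finite type.

We use the conjugate Milnor generators of the dual Steenrod algebra, $$\A_* = P(\zeta_1, \zeta_2, \dots) \otimes E(\tau_0, \tau_1, \dots), \qquad |\zeta_i| = 2p^i-2, \quad |\tau_i| = 2p^i-1.$$ Thus $\psi \zeta_k = \sum \zeta_i \otimes \zeta_{k-i}^{p^i}$ and $\psi \tau_k = 1 \otimes \tau_k + \sum \tau_i \otimes \zeta_{k-i}^{p^i}$. There are $O(h)$ generators of degree at most $2q^2$, so
\begin{equation} \label{small} \sum_{e \leq 2q^2} \dim \A_e \leq p^{O(h^2)}. \end{equation}

Choose polynomial generators $x_i \in \pi_{2i}(MU)$ such that the $x_{p^k-1}$ are the Hazewinkel generators, and put $x_0 = p$. Connective Morava $K$-theory is $k(h) = MU/(x_i : i \neq q-1)$. Its homotopy is $\Fp[x_{q-1}]$, and its homology is the subalgebra of $\A_*$ on all the generators except $\tau_h$. We write $K = K(h)$ for the periodic theory, and call a map \emph{$K$-essential} if it is nonzero on $K_*(-)$. By the K\"unneth formula, a smash product of $K$-essential maps is $K$-essential.

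\section{The homotopy of $y(h)$ in a range} \label{ySection}

In this section we compute $\pi_*(y(h))$ below degree $qd$. We begin by recalling the construction from \cite[Section 3]{MRS}, which is also the source of the connection with triple loop spaces.

By a theorem of Hopkins, $H\Fp$ is the Thom spectrum of a $p$-local spherical fibration over $\Omega^2 S^3$. Restrict this fibration to the homotopy fibre of the looped James--Hopf map $\Omega^2 S^3 \to \Omega^2 S^{2q+1}$. The resulting Thom spectrum is an associative ring spectrum $y = y(h)$, and the map $y \to H\Fp$ identifies $$H_*(y) = P(\zeta_1, \dots, \zeta_h) \otimes E(\tau_0, \dots, \tau_{h-1}) \subset \A_*.$$ In particular $y \to H\Fp$ is $d$-connected, and $\pi_d(y) \cong \Fp$. Let $v$ be a generator of this group.

\begin{proposition} \label{yHomotopy} For $i<qd$ we have $\pi_i(y) \cong H_i(\Omega^3 S^{2q+1})$. \end{proposition}

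\begin{proof} Let $\Lambda = \Sigma^\infty_+ \Omega^3 S^{2q+1}$. A Thom spectrum is a colimit, and we may compute the colimit over $\Omega^2 S^3$ first along the fibres of the James--Hopf map. This makes $y$ a $\Lambda$-module with $\Sph \wedge_\Lambda y \simeq H\Fp$.

The ring $\Lambda$ is the free $E_3$-algebra on the spectrum $S^d$. It is therefore graded by weight, $\Lambda = \bigvee_{w \geq 0} \Lambda_w$. Here $\Lambda_0 = \Sph$, and for $w \geq 1$ the spectrum $\Lambda_w = \mathrm{Conf}_w(\mathbb{R}^3)_+ \wedge_{\Sigma_w} S^{wd}$ has cells in dimensions from $wd$ to $wd+2(w-1)$.

Put $\Fil^w \Lambda = \bigvee_{i \geq w} \Lambda_i$ and $\Fil^w y = \tau_{\geq wd}\, y$. The functor $Z \mapsto (\tau_{\geq wd} Z)_w$ is lax monoidal, and $\Fil^w \Lambda$ is $wd$-connective. Hence $\Fil y$ is a module over $\Fil \Lambda$. Form the filtered spectrum $$J = \Sph \wedge_{\Fil \Lambda} \Fil y.$$ Then $\Fil^w J$ is $wd$-connective, $\Fil^0 J = H\Fp$, and $\gr J = \Sph \wedge_\Lambda \gr y$. We have $\gr^0 J = \tau_{<d}\, y = H\Fp$, and the map $\Fil^0 J \to \gr^0 J$ is an isomorphism on $\pi_0$. Thus $\Fil^1 J \simeq *$.

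Let $C$ be the cofibre of the map of graded $\Lambda$-modules $\Lambda \wedge \gr^0 y \to \gr y$. Then $C_0 \simeq *$, and $\Sph \wedge_\Lambda C$ is the positive weight part of $\gr J$. We show by induction that $C_w \simeq *$ for $w<q$.

If $C$ vanishes in weights below $w$, then it agrees with $\Sph \wedge_\Lambda C$ in weights up to $w$. So $\gr^i J \simeq *$ for $0<i<w$, which gives $\Fil^w J \simeq *$. Therefore $$C_w \simeq \gr^w J \simeq \Sigma \Fil^{w+1} J$$ has no homotopy in degrees up to $(w+1)d$. On the other hand, $C_w$ is the cofibre of $\Lambda_w \wedge H\Fp \to \gr^w y$, so it has no homotopy above degree $\max(wd+2w-1, (w+1)d-1)$. For $w<q$ this is less than $(w+1)d$, so $C_w \simeq *$.

It follows that $\pi_i(y) = H_i(\Lambda_w) = H_i(\Lambda)$ whenever $wd \leq i < (w+1)d$ and $w<q$. \end{proof}

Let $B = P(\zeta_i : i>h) \otimes E(\tau_i : i \geq h)$ be the quotient Hopf algebra $\A_* /\!/ H_*(y)$. The Adams $E_2$-term of $y$ is $\Ext_B(\Fp,\Fp)$. The coproduct formulae show that the generators of $B$ with $i \leq 2h$ are primitive. In stems below $2q^2$, the $E_2$-term is therefore the free graded-commutative algebra on the following classes:
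\begin{center}
\begin{tabular}{lll}
$v_i$ & in stem $2p^i-2$ & for $i \geq h$, \\
$h_{i,l}$ & in stem $2p^l(p^i-1)-1$ & for $i>h$, $l \geq 0$, \\
$b_{i,l}$ & in stem $2p^{l+1}(p^i-1)-2$ & for $i>h$, $l \geq 0$.
\end{tabular}
\end{center}
We normalize so that $v_h$ detects $v$.

\begin{corollary} \label{collapse} In stems below $qd$, every class in this $E_2$-term is a permanent cycle. \end{corollary}

\begin{proof} By \cite[Chapter III]{CLM}, $H_*(\Omega^3 S^{2q+1})$ is free graded-commutative on generators of exactly the listed degrees. By Proposition \ref{yHomotopy}, $E_2$ and $E_\infty$ then have the same finite dimension in each stem below $qd$. \end{proof}

\begin{definition} For each $b_{i,l}$ with $i>H$ and stem below $qd$, choose a class in $\pi_*(y)$ which it detects. Let $\mathcal{B}$ be the set of monomials in these classes, multiplied in some fixed order. \end{definition}

\begin{lemma} \label{count} There are at least $p^{\binom{h-2g}{3}}$ monomials in $\mathcal{B}$ of degree at most $2h^2p^{-g}q^2$. \end{lemma}

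\begin{proof} Put $s = i+l+1$, so that $b_{i,l}$ has stem less than $2p^s$. For each $s$ with $H+2 \leq s \leq 2h-g$, there are $s-H-1$ such generators with $i>H$. This is at most $h^2$ generators in all. Allow each of them any exponent less than $p^{2h-g-s}$. The resulting monomials satisfy the degree bound, and the base $p$ logarithm of their number is $\sum_s (s-H-1)(2h-g-s) = \binom{h-2g}{3}$. \end{proof}

\section{Detecting products} \label{DetectSection}

The aim of this section is to show that a $K$-essential map from a complex of small dimension supports independent products with the classes of $\mathcal{B}$.

\begin{proposition} \label{detect} Let $Z$ be a finite spectrum with cells in dimensions between $-\Delta$ and $\Delta$, where $\Delta<p^H-1$. Let $\varepsilon : Z \to \Sph$ be $K$-essential, and let $F$ be the $(2\Delta+1)$-skeleton of $k(h)$. Then there is a class $z \in \pi_*(F \wedge Z)$ of degree at most $\Delta$ with the following property. For each $a \geq 0$, the classes $$\lambda v^a \wedge \varepsilon_*(z) \in \pi_*(y \wedge F), \qquad \lambda \in \mathcal{B}, \quad |\lambda|+ad+\Delta \leq q^2,$$ are linearly independent over $\Fp$. \end{proposition}

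We will map $F$ to a spectrum which resembles $k(h)$ in low degrees, but is too small to kill the classes of $\mathcal{B}$. Let $X = X(p^H)$ be Ravenel's Thom spectrum over $\Omega SU(p^H)$. It is an $E_2$-ring, and there is a $(2p^H-1)$-connected $E_2$-map $X \to MU$. In particular, $x_i$ may be regarded as a class in $\pi_*(X)$ for $i<p^H$. As a comodule algebra \cite[Sections 3.1 and 6.5]{Rav}, $$H_*(X) = P(\zeta_1, \dots, \zeta_H) \otimes P(x_i : i<p^H, \ i+1 \textrm{ not a power of } p).$$ Let $R$ be the ring spectrum $y \wedge X$.

\begin{lemma} \label{RHomotopy} In stems below $qd-1$, the Adams $E_\infty$-term of $R$ is free graded-commutative on the following classes:
\begin{itemize}
\item the $v_i$ with $i \geq h$, and the $h_{i,l}$ and $b_{i,l}$ with $i>H$, all coming from $y$;
\item $\zeta_1, \dots, \zeta_h$, and the $x_i$ with $i<p^H$ and $i+1$ not a power of $p$.
\end{itemize}
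Up to units, $x_{q-1}$ is detected by $v_h$, and for $h<k \leq H$ the class $x_{p^k-1}$ is detected by $v_k$ plus decomposables. For $k<h$, the class $x_{p^k-1}$ is zero in $\pi_*(R)$. \end{lemma}

\begin{proof} The $E_2$-term is $\Ext_B(\Fp,H_*(X))$. The classes $\zeta_1, \dots, \zeta_h$ and $x_i$ in $H_*(X)$ are $B$-primitive. For $h<k \leq H$, define new polynomial generators $\zeta'_k$ recursively by $\zeta_k = \sum_{h<i \leq k} \zeta'_i \zeta_{k-i}^{p^i}$. Since $H \leq 2h$, each $\zeta_{k-i}$ appearing here is primitive, and the coaction on $\zeta'_k$ is $1 \otimes \zeta'_k + \zeta_k \otimes 1$.

Thus $H_*(X)$ is the tensor product of a trivial comodule algebra with the sub-Hopf algebra $P(\zeta_{h+1}, \dots, \zeta_H)$ of $B$. By change of rings, $E_2$ is free on the listed classes in stems below $2q^2$.

The generators of the first kind are permanent cycles in stems below $qd$, by Corollary \ref{collapse}. Those of the second kind are permanent cycles because $E_2$ has no classes in odd stems below $2p^H$. So no differential leaves a stem below $qd$.

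In the Adams spectral sequence of $MU$, and hence in that of $X$, the class $x_{p^k-1}$ is detected up to a unit by the cobar cycle $\sum_i [\tau_i] \zeta_{k-i}^{p^i}$. For $h \leq k \leq H$ this maps to $\sum_{i \geq h} v_i \zeta_{k-i}^{p^i}$. Finally, below degree $d$ we have $\pi_*(R) = H_*(X)$, and $x_{p^k-1}$ has trivial mod $p$ Hurewicz image. \end{proof}

Since $X$ is an $E_2$-ring, right $X$-modules form a monoidal category. Let $k'$ be the smash product over $X$ of the modules $X/x_i$, for $0 \leq i<p^H$ and $i \neq q-1$. We place the factors with $i = p^k-1$ and $k<h$ first. Base change to $MU$ gives a $(2p^H-1)$-connected map $k' \to k(h)$ under $X$.

\begin{lemma} \label{quotient} The classes $\lambda v^a x_{q-1}^u$ of degree at most $q^2$, for fixed $a,u \geq 0$ and varying $\lambda \in \mathcal{B}$, have linearly independent images under $\pi_*(R) \to \pi_*(y \wedge k')$. \end{lemma}

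\begin{proof} Let $k''$ be obtained from $k'$ by omitting the first $h$ factors. For an omitted factor $X/x_i$, the spectrum $y \wedge X/x_i$ is the cofibre of left multiplication by $x_i$ on $R$. This is null as a map of right $R$-modules, by Lemma \ref{RHomotopy}. So $R \to y \wedge X/x_i$ is split injective as a map of right $X$-modules. Smashing on the right with the later factors, and repeating, shows that $y \wedge k'' \to y \wedge k'$ is split injective.

We now work in degrees below $qd-1$, a range which includes $q^2$. By Lemma \ref{RHomotopy}, the $x_i$ occurring in $k''$ are detected by part of a system of free generators of $E_\infty(R)$. This system may be chosen to contain, in addition, $v_h$ and the $b_{i,l}$ with $i>H$. Inductively, each of these $x_i$ acts injectively on the quotient of $\pi_*(R)$ by the previous ones, because it does so on the associated graded. Hence $\pi_*(y \wedge k'')$ is the quotient of $\pi_*(R)$ by all of them, and its associated graded is free on the remaining generators. There, our classes are detected by unit multiples of the distinct monomials $\lambda v_h^{a+u}$. \end{proof}

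\begin{proof}[Proof of Proposition \ref{detect}] The quotient $k(h)_*(Z)/x_{q-1}$ embeds in $H_*(Z)$, so $k(h)_*(Z)$ is generated as a module in degrees at most $\Delta$. Since $\varepsilon$ is $K$-essential, some generator has nonzero image in $\pi_*(k(h))$. After scaling, that image is $x_{q-1}^u$ for some $u$, with $ud \leq \Delta$. The spectrum $(k(h)/F) \wedge Z$ is $(\Delta+1)$-connected, so this generator lifts to a class $z \in \pi_{ud}(F \wedge Z)$.

As $2\Delta+1<2p^H-1$, the inclusion $F \to k(h)$ lifts to $k'$, and the lift carries $\varepsilon_*(z)$ to the image of $x_{q-1}^u$. The result now follows from Lemma \ref{quotient}. \end{proof}

\section{A highly connected space carrying $v_h$} \label{SeedSection}

To multiply an unstable class by $v$, we will precompose it with the map constructed in this section. It is important that the domain has dimension only $d$, and that its connectivity is more than half of this.

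\begin{lemma} \label{seed} There is a finite simply connected complex $W$, with cells in dimensions between $5d/9$ and $d$, and a stable map $s : W \to \Sph$, such that $s$ is $K$-essential and $v = s_*(\omega)$ for some $\omega \in \pi_d(y \wedge W)$. \end{lemma}

\begin{proof} Let $I$ be the fibre of $\Sph \to H\Fp$. It is a nonunital $E_\infty$-ring, and $\Omega H\Fp \to I$ is a map of such rings. Dyer--Lashof operations are stable, so they commute with the boundary map $\delta : \A_{e+1} \to H_e(I)$. This map is an isomorphism for $e \geq 0$.

We construct finite complexes $W_i$ of dimension $2p^i-2$, with stable maps $W_i \to I$, and classes $z_i \in H_{2p^i-2}(W_i)$ which map to $\delta(\tau_i + \textrm{decomposables})$.

Let $W_1 = S^{2p-3} \cup_p e^{2p-2}$, mapped to $\Sph$ by an extension of $\alpha_1$. This map lifts to $I$. The Milnor operation $Q_1$ is nonzero on the bottom class of its cofibre, so $z_1$ exists.

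Given $W_i$, form the extended power $D_pW_i = (W_i^{\wedge p})_{h\Sigma_p}$, which maps stably to $I$ through $D_pI$. Let $W_{i+1}$ be its $(2p^{i+1}-2)$-skeleton, and let $z_{i+1} = Q^{p^i}z_i$. This class has the required image, by the Cartan formula and Steinberger's formula $Q^{p^i}\tau_i = \tau_{i+1}$ \cite[Section III.2]{BMMS}.

Put $W = W_h$, and let $s$ be the composite $W \to I \to \Sph$. The lowest class in $\widetilde{H}_*(D_pW_1)$ is $\beta Q^{p-1}$ of the bottom class of $W_1$, and it has degree $2p^2-2p-2$. Each further step multiplies the bottom dimension by at least $p$. The cells of $W$ therefore have dimension at least $$(2p^2-2p-2)p^{h-2} \geq 10q/9 > 5d/9.$$

Let $E$ be either $y$ or $k(h)$. The map $E \to H\Fp$ is $d$-connected, so $z_h$ lifts to some $\omega \in \pi_d(E \wedge W)$. If $s_*(\omega)$ were zero, then the image of $\omega$ in $\pi_d(E \wedge I)$ would come from $\pi_{d+1}(E \wedge H\Fp)$. The subalgebra $H_*(E) \subset \A_*$, or its conjugate, would then contain an indecomposable of degree $d+1$. This is false. So $s_*(\omega)$ generates $\pi_d(E) \cong \Fp$, which gives both claims. \end{proof}

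Put $e = d+2$. By the Freudenthal theorem, $s$ is represented by a map of spaces $\Sigma^e W \to S^e$. If a space $U$ is an $e$-fold suspension, we thus get a map of spaces $U \wedge W \to U$. Its domain is again an $e$-fold suspension, so we may iterate to obtain maps of spaces
\begin{equation} \label{iterate} s_a : U \wedge W^{\wedge a} \longrightarrow U \end{equation}
which stabilize to $1 \wedge s^{\wedge a}$. Since $s$ is zero on homology, $s_a$ has stable Adams filtration at least $a$.

\section{The Goodwillie tower and its dual} \label{TowerSection}

In this section we find a class in layer $q$ of the Goodwillie tower of $S^n$ which is detected by a stable map out of an iterated loop space of $S^n$.

\subsection{Recollections}

Write $P_i$ for Goodwillie's $i$-excisive approximation and $\partial_i$ for the $i$-th derivative \cite{Goo}. When no functor is named, the identity functor of based spaces is meant. Let $\rho$ be the permutation representation $\mathbb{R}^i$ of $\Sigma_i$, and let $\bar{\rho}$ be its reduced version.

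When $i = p^k$, we identify the permuted set with $V = (\mathbb{Z}/p)^k$. Then $GL_k(\Fp)$ acts on the Thom spectrum $BV^{m\rho}$ for each $m \in \mathbb{Z}$. We write $\mathrm{St}(BV^{m\rho})$ for the summand split off by the Steinberg idempotent. We use the following known results.

\begin{enumerate}
\item[(G1)] The tower $P_i(S^n)$ converges to $S^n$, and $P_i(S^n) \to P_{i-1}(S^n)$ is a principal fibration with fibre $\Omega^\infty \DD_i$, where $\DD_i = (\partial_i \wedge S^{n\rho})_{h\Sigma_i}$. The spectrum $\partial_i$ is a finite wedge of $(1-i)$-spheres, so $\DD_i$ is $2i$-connected \cite{Goo, AM}.
\item[(G2)] The spectrum $\DD_i$ is contractible unless $i$ is a power of $p$. For $k \geq 1$, $H^*(\DD_{p^k})$ is free over the subalgebra $\A(k-1)$ of the Steenrod algebra generated by $\beta$ and the $\mathcal{P}^{p^l}$ with $l \leq k-2$ \cite{AM}.
\item[(G3)] For $m$ odd, put $G_i(m) = (\partial_i^\vee \wedge S^{-m\rho})_{h\Sigma_i}$. This is contractible unless $i$ is a power of $p$. The inclusion of the Tits building in the partition complex gives $G_{p^k}(m) \simeq \Sigma^k \mathrm{St}(BV^{-m\rho})$. Also $\DD_{p^k} \simeq \Sigma^{-k} \mathrm{St}(BV^{n\rho})$ \cite{AD}. (The first two assertions are statements about homology with sign coefficients, so they hold for odd $m$ of either sign.)
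\item[(G4)] The functor $C_j = \Sigma^j \Sigma^\infty \Omega^j$ has derivatives $\partial_i C_j = \Sigma^j \mathrm{Conf}_i(\mathbb{R}^j)_+ \wedge S^{-j\rho}$ \cite{Aro}. These are built from finitely many free $\Sigma_i$-cells, so $P_qC_j(S^m)$ is a finite spectrum.
\end{enumerate}

The natural transformation $\Omega^j \to \Omega^\infty \Sigma^\infty \Omega^j$ induces a map of Goodwillie towers. It thus gives equivariant maps $\partial_i \to \partial_i C_j$, and hence a map of spectra $$\gamma_j : \DD_q \longrightarrow (\partial_q C_j \wedge S^{n\rho})_{h\Sigma_q} \longrightarrow P_qC_j(S^n).$$ All of these are compatible with the evaluation maps $C_{j+1} \to C_j$. The result we are aiming for is the following.

\begin{proposition} \label{pairing} There are an integer $j = O(hq)$, finite spectra $T'$ and $L$, and maps $T' \to P_qC_j(S^n)^\vee$ and $L \to \DD_q$, such that the composite $$T' \wedge L \longrightarrow P_qC_j(S^n)^\vee \wedge \DD_q \xrightarrow{1 \wedge \gamma_j} P_qC_j(S^n)^\vee \wedge P_qC_j(S^n) \longrightarrow \Sph$$ is $K$-essential. The cells of $T'$ and $L$ have dimensions of absolute value $O(hq)$, and $T'$ has at most $p^{O(h^2)}$ cells. \end{proposition}

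\subsection{The dual tower}

\begin{lemma} \label{compare} The fibre of $\partial_i \to \partial_i C_j$ is a finite spectrum with cells in dimensions at most $-j$. \end{lemma}

\begin{proof} The functors $\Omega^j$ and $P_i(\mathrm{id}) \circ \Omega^j$ agree to order $i$, so they have the same $i$-th derivative, namely $\Sigma^{-j}\partial_i$. The latter functor is a finite tower with layers $$Y \longmapsto \Omega^\infty (\partial_b \wedge (\Sigma^\infty \Omega^j Y)^{\wedge b})_{h\Sigma_b}, \qquad 1 \leq b \leq i.$$ The $i$-th derivative of the $b$-th layer is a wedge indexed by the partitions of $\{1, \dots, i\}$ into $b$ blocks. A partition with blocks of sizes $i_1, \dots, i_b$ contributes $\partial_b \wedge \bigwedge_l \Sigma^{-j}\partial_{i_l}C_j$.

The space $\mathrm{Conf}_i(\mathbb{R}^j)$ has no homology above degree $(i-1)(j-1)$, so by (G4) the spectra $\partial_{i_l}C_j$ have no cells of positive dimension. Neither does $\partial_b$. The derivative of the $b$-th layer therefore has cells in dimensions at most $-bj$. The fibre in question is built from the $j$-fold suspensions of these derivatives for $b \geq 2$. \end{proof}

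For odd $m \geq 1$, define $$T_i(m) = \operatorname{colim}_j \ P_iC_j(S^m)^\vee.$$ Since $\partial_iC_j$ is finite and free, the norm map identifies the dual of $(\partial_iC_j \wedge S^{m\rho})_{h\Sigma_i}$ with $((\partial_iC_j)^\vee \wedge S^{-m\rho})_{h\Sigma_i}$. By Lemma \ref{compare} we obtain cofibre sequences $$T_{i-1}(m) \longrightarrow T_i(m) \longrightarrow G_i(m),$$ starting from $T_0(m) = *$. The same lemma shows that
\begin{equation} \label{rate} \textrm{the cofibre of } P_qC_j(S^n)^\vee \to T_q(n) \textrm{ is $(j-nq)$-connective.} \end{equation}

The assembly maps $\Sigma^2 P_iC_j(S^{n-2}) \to P_iC_j(S^n)$ induce compatible maps $$\sigma : \Sigma^2 T_i(n) \longrightarrow T_i(n-2).$$ On an $i$-homogeneous functor, assembly is induced by the diagonal $S^2 \to S^{2\rho}$. So the induced map $\sigma : \Sigma^2 G_i(n) \to G_i(n-2)$ comes from the zero section $S^0 \to S^{\mathbb{C} \otimes \bar{\rho}}$.

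\subsection{Survival of the top layer}

For $0 \leq k \leq h$, put $$r_k = p^{k(k-1)/2} \prod_{i=1}^k \frac{p^{h-i+1}-1}{p^i-1}, \qquad \kappa_k = \frac{p^k-1}{q-1}\, r_k.$$ The dimensions $r_k$ in the next lemma are well known (compare \cite{BR}). We recompute them by the character method of \cite{HKR}, since we also need the effect of $\sigma$.

\begin{lemma} \label{ranks} Let $0 \leq k \leq h$. For $m$ odd, $K_*(G_{p^k}(m))$ has dimension $r_k$ over $K_*$ and is concentrated in degrees congruent to $k+1$ mod $2$. The kernel and cokernel of $$\sigma_* : K_*(\Sigma^2 G_{p^k}(n)) \longrightarrow K_*(G_{p^k}(n-2))$$ each have dimension at most $\kappa_k$. If $k=h$, then $\sigma_* = 0$. \end{lemma}

\begin{proof} The case $k=0$ is clear, so let $k \geq 1$. Let $E$ be the Morava $E$-theory of the height $h$ Honda formal group over $\Fp$. The $E$-cohomology of $BV^{-m\rho}$, and of its summands, is finitely generated and free. We may therefore compute $K$-cohomology in two steps: first base change along the map $E^0 \to \mathbb{Z}_p$ classifying the Lubin--Tate law with $[p](x) = px+x^q$, and then reduce mod $p$.

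After the first step, $E^0(BV)$ becomes $$\mathcal{O} = \mathbb{Z}_p[z_1, \dots, z_k]/(pz_i+z_i^q).$$ Let $\Gamma \cong (\mathbb{Z}/p)^h$ be the group of roots of $px+x^q$ under the formal group law. Each nonzero root has valuation $1/(q-1)$. The ring $\mathcal{O} \otimes \overline{\mathbb{Q}}_p$ is the ring of functions on the finite set $\mathrm{Hom}(V^*,\Gamma)$.

Since $\bar{\rho}$ admits a $V$-invariant complex structure, the cohomology of $BV^{-m\rho}$ becomes a free $\mathcal{O}$-module $M$ of rank one, in odd degree. This proves the parity statement. It also exhibits $M \otimes \overline{\mathbb{Q}}_p$ as a sum of lines $M_\varphi$, indexed by $\varphi \in \mathrm{Hom}(V^*,\Gamma)$ and permuted by $GL_k(\Fp)$.

We claim that the lines with $\varphi$ not injective contribute no copy of the Steinberg representation. Choose a line $\ell \subset \ker \varphi$. The stabilizer of $\varphi$ contains the group $\mathcal{U} \rtimes GL(\ell)$ of automorphisms which induce the identity on $V^*/\ell$. Here $\mathcal{U}$ is the unipotent radical of the parabolic subgroup preserving $\ell$. As $p$ is odd, $\mathcal{U}$ lies in the commutator subgroup of $\mathcal{U} \rtimes GL(\ell)$, so it acts trivially on $M_\varphi$.

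A generator of $GL(\ell)$ permutes $V$ with $p^{k-1}$ cycles of length $p-1$, and fixes the other points. It therefore has degree $-1$ on $S^{-m\rho}$, and multiplies the Thom class by a unit congruent to $-1$ modulo the maximal ideal of $\mathcal{O}$. So it acts nontrivially on $M_\varphi$. However, the $\mathcal{U}$-invariants of the Steinberg representation form the Steinberg representation of $GL(\ell) \times GL(V^*/\ell)$, on which $GL(\ell)$ acts trivially. The claim follows by Frobenius reciprocity.

The injective $\varphi$ form free orbits, one for each $k$-dimensional subspace of $\Gamma$. Each orbit contributes $p^{k(k-1)/2}$ copies of the Steinberg representation. So the summand of $M$ cut out by the Steinberg idempotent is a lattice of rank $r_k$.

Under the Thom isomorphism for $\mathbb{C} \otimes \bar{\rho}$, which is $GL_k(\Fp)$-equivariant, $\sigma^*$ is multiplication by the Euler class. This acts on $M_\varphi$ by $\prod_{\alpha \in V^* \setminus 0} \varphi(\alpha)$, which has valuation $(p^k-1)/(q-1)$ when $\varphi$ is injective. The determinant of $\sigma^*$ on our lattice thus has valuation $\kappa_k$. Its kernel and cokernel mod $p$ therefore have dimension at most $\kappa_k$. When $k=h$, the product runs over all nonzero roots of $px+x^q$, so $\sigma^*$ is multiplication by $p$. \end{proof}

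\begin{lemma} \label{top} The map $T_q(n) \to G_q(n)$ is $K$-essential. \end{lemma}

\begin{proof} Otherwise the boundary map $\delta : K_*(G_q(n)) \to K_{*-1}(T_{q-1}(n))$ is injective. Its image then has dimension $r_h = \kappa_h$ and lies in a single parity. By Lemma \ref{ranks} we have $\sigma_* \delta = \delta \sigma_* = 0$. So this image lifts to the $K$-homology of the fibre of $\sigma : \Sigma^2 T_{q-1}(n) \to T_{q-1}(n-2)$.

That fibre is built from the fibres of $\sigma$ on the $G_{p^k}$ with $k<h$. The $K$-homology of the $k$-th of these consists of a kernel in one parity and a cokernel in the other. In each parity its dimension is at most $\kappa_k$. We conclude that $\kappa_h \leq \sum_{k<h} \kappa_k$. This is impossible, because for $1 \leq k \leq h$ we have $$\frac{\kappa_{k-1}}{\kappa_k} = \frac{p^{k-1}-1}{p^{k-1}(p^{h-k+1}-1)} < \frac{1}{p-1} \leq \frac{1}{2}.$$ \end{proof}

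\subsection{Bounding dimensions}

\begin{lemma} \label{skeleta} Let $Z$ be $T_q(n)$ or $\DD_q$. Then $K_*(Z)$ is the image of the $K$-homology of a skeleton of dimension $O(hq)$. \end{lemma}

\begin{proof} Write $x = x_{q-1}$, and let $\overline{K}$ be the cofibre of $k(h) \to K$. The $Q_h$-homology of $H_*(BV)$ lies in even degrees at most $2k(q-1)$. So the $x$-Bockstein spectral sequence has no further differentials, and $k(h)_*(BV)$ is the sum of a module killed by $x$ and a free module generated in those degrees.

By (G3) and the Thom isomorphism, it follows that $x$ annihilates $\overline{K}_m(\DD_q)$, and $\overline{K}_m(G_{p^k}(n))$ for $k \leq h$, whenever $m \geq m_0 = (n+2h)q$. The spectrum $Z$ is built from at most $h+1$ of these, so $x^{h+1}$ annihilates $\overline{K}_m(Z)$ for $m \geq m_0$.

Every element of $K_m(Z)$ is divisible by $x^{h+1}$. Hence $k(h)_m(Z) \to K_m(Z)$ is onto for $m \geq m_0+(h+1)d$. Every element of $k(h)_m(Z)$ comes from the $m$-skeleton, and $K$ has period $d$. So the skeleton of dimension $m_0+(h+2)d$ suffices. \end{proof}

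\begin{proof}[Proof of Proposition \ref{pairing}] The maps $\gamma_j$ define a pairing between $K_*(T_q(n))$ and $K_*(\DD_q)$, which factors through $K_*(G_q(n))$. Apply naturality of the norm to $\partial_q \to \partial_qC_j$. This shows that the pairing between $K_*(G_q(n))$ and $K_*(\DD_q)$ is the one given by the norm map $$K \wedge \DD_q = (K \wedge \partial_q \wedge S^{n\rho})_{h\Sigma_q} \longrightarrow (K \wedge \partial_q \wedge S^{n\rho})^{h\Sigma_q} = K^{G_q(n)}.$$ The cofibre of this map is a module over the Tate spectrum $K^{t\Sigma_q}$, which is contractible \cite{GS}. So this pairing is perfect. By Lemma \ref{top}, the pairing between $K_*(T_q(n))$ and $K_*(\DD_q)$ is nonzero.

Let $T' \subset T_q(n)$ and $L \subset \DD_q$ be the skeleta of Lemma \ref{skeleta}. Their cells have dimension at least $-nq$. By (\ref{rate}), the inclusion of $T'$ lifts to $P_qC_j(S^n)^\vee$ for some $j = O(hq)$. Finally, by (G3), the number of cells of $T'$ is at most the total dimension, in degrees $O(hq)$, of the $H_*(B(\mathbb{Z}/p)^k)$ with $k \leq h$. This is at most $p^{O(h^2)}$. \end{proof}

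\section{Lifting to the sphere} \label{LiftSection}

In this section we realize the class of Proposition \ref{pairing} by a map into $\Omega^j S^n$. Arone and Mahowald \cite{AM} use vanishing lines to show that the layers above $q$ have no $v_h$-periodic homotopy. We follow the same idea, keeping track of dimensions.

Fix $j$, $T'$ and $L$ as in Proposition \ref{pairing}. The map $C_j(S^n) \to P_qC_j(S^n)$ gives a map of spectra $$\theta : T' \wedge \Sigma^j \Sigma^\infty \Omega^j S^n \longrightarrow \Sph.$$

\begin{lemma} \label{vanishing} Let $k>h$, and put $\nu_k = 2(p-1)p^{k-1}-1$. Let $Z$ be a finite spectrum of dimension at most $a\nu_k$. Then every map $Z \to \Sigma \DD_{p^k}$ of Adams filtration at least $a$ is null. \end{lemma}

\begin{proof} The algebra $\A(k-1)$ agrees with the Steenrod algebra $\A$ in degrees up to $\nu_k$. Suppose that a bounded below $\A$-module $M$ is free over $\A(k-1)$. Then $\A \otimes_{\A(k-1)} M \to M$ is a surjection from a free $\A$-module. Its kernel is again free over $\A(k-1)$, and begins at least $\nu_k+1$ degrees higher than $M$.

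By (G2), $H^*(\Sigma \DD_{p^k})$ therefore has a free resolution whose $s$-th term lies in degrees greater than $s(\nu_k+1)$. So the Adams $E_2$-term for $[Z,\Sigma \DD_{p^k}]$ vanishes in all filtrations $s \geq a$. The target is bounded below and of finite type, so the Adams filtration is Hausdorff and the result follows. \end{proof}

\begin{proposition} \label{unstable} There is a finite complex $U$ of dimension $O(hq)$, which is an $e$-fold suspension, and a map of spaces $f : U \to \Omega^j S^n$, such that $$\varepsilon = \theta \circ (1 \wedge \Sigma^j f) : T' \wedge \Sigma^j U \longrightarrow \Sph$$ is $K$-essential. \end{proposition}

\begin{proof} The spectrum $\Sigma^{-j-e} L \wedge W^{\wedge a}$ has cells in dimensions from $5ad/9-O(hq)$ to $ad+O(hq)$. For a suitable $a = a_h = O(h)$, it is therefore a suspension spectrum, by the Freudenthal theorem. So there is a finite $e$-fold suspension $U_h$ with $\Sigma^\infty \Sigma^j U_h \simeq L \wedge W^{\wedge a_h}$. The composite of $1 \wedge s^{\wedge a_h}$ with $L \to \DD_q$ has an adjoint $$f_h : U_h \longrightarrow \Omega^j \Omega^\infty \DD_q \longrightarrow \Omega^j P_q(S^n).$$

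Suppose that $k>h$ and that $f_{k-1} : U_{k-1} \to \Omega^j P_{p^{k-1}}(S^n)$ has been constructed. Let $\delta_{k-1} = j+\dim U_{k-1}$. By (G1) and (G2), the only obstruction to lifting $f_{k-1}$ to $\Omega^j P_{p^k}(S^n)$ is a stable map $\Sigma^j U_{k-1} \to \Sigma \DD_{p^k}$. Put $$a_k = \Big\lceil \frac{\delta_{k-1}}{\nu_k-d} \Big\rceil, \qquad U_k = U_{k-1} \wedge W^{\wedge a_k}.$$ Then $\delta_k = \delta_{k-1}+a_kd \leq a_k\nu_k$. By Lemma \ref{vanishing}, the obstruction vanishes after precomposition with the map $s_{a_k}$ of (\ref{iterate}). Let $f_k$ be a lift of $f_{k-1} \circ s_{a_k}$.

Since $p \geq 3$, we have $\nu_k-d \geq p^{k-h-1}d$, and hence $\delta_k \leq (1+p^{h+1-k})\delta_{k-1}+d$. The product $\prod_{i \geq 0}(1+p^{-i})$ is less than $5$, so $$\delta_{2h} \leq 5(\delta_h+hd) = O(hq).$$ The fibre of $S^n \to P_{q^2}(S^n)$ is $2q^2$-connected. For large $h$, the map $f_{2h}$ therefore lifts to a map $f$ from $U = U_{2h}$ to $\Omega^j S^n$.

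It remains to identify $\varepsilon$. The map $\Omega^j S^n \to \Omega^\infty \Sigma^{-j} P_qC_j(S^n)$ factors through $\Omega^j P_q(S^n)$, as part of a map of Goodwillie towers. By the classification of homogeneous functors \cite{Goo}, its restriction to the layer $\Omega^j \Omega^\infty \DD_q$ is the infinite loop map $\Omega^\infty \Sigma^{-j} \gamma_j$. The projection of $f$ to $\Omega^j P_q(S^n)$ is $f_h$ precomposed with maps of the form (\ref{iterate}). So $\varepsilon$ is the smash product of a smash power of $s$ with the map of Proposition \ref{pairing}. Both are $K$-essential. \end{proof}

\section{Proof of Theorem \ref{main}} \label{ProofSection}

We now multiply $f$ by a high power of $v$. This makes its domain so highly connected that the products with classes of $\mathcal{B}$ lie in the stable range, where they can be counted.

\begin{proof}[Proof of Theorem \ref{main}] As in Section \ref{PreSection}, we may take $n \geq 3$ odd. Given a large $N$, choose $h$ with $q^2/p^2<N \leq q^2$. Note that $hq = o(N)$ and $hq = o(p^H)$.

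Take $j$, $T'$, $U$, $f$ and $\varepsilon$ as in Proposition \ref{unstable}. The spectrum $Z = T' \wedge \Sigma^j U$ has cells in dimensions between $-\Delta$ and $\Delta$, for some $\Delta = O(hq)$. Proposition \ref{detect} therefore applies, and provides a skeleton $F$ of $k(h)$ and a class $z \in \pi_*(F \wedge Z)$.

Let $a = \lceil 9N/(10d) \rceil$ and $M = \lceil N/2 \rceil$. By Lemma \ref{seed}, the space $U \wedge W^{\wedge a}$ is $(M-1)$-connected. So $f \circ s_a$ lifts to the $(M-1)$-connected cover $Y$ of $\Omega^j S^n$. For each $\lambda \in \mathcal{B}$ of degree at most $N/20$, push $\lambda \omega^a \wedge z$ forward along this lift, to obtain a class $$c_\lambda \in \pi_*(y \wedge F \wedge \Sigma^j T' \wedge \Sigma^\infty Y).$$ Its degree is at most $N' = N/20+ad+\Delta = 19N/20+o(N)$.

The map $\theta$ carries $c_\lambda$ to $\pm \lambda v^a \wedge \varepsilon_*(z) \in \pi_*(y \wedge F)$. Since $N' \leq q^2$, these images are linearly independent by Proposition \ref{detect}. For large $N$ we have $2h^2p^{-g}q^2 \leq N/20$, so Lemma \ref{count} gives
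\begin{equation} \label{lower} \sum_{m \leq N'} \rank \pi_m(y \wedge F \wedge \Sigma^j T' \wedge \Sigma^\infty Y) \geq p^{\binom{h-2g}{3}}. \end{equation}

The spectrum $y \wedge F \wedge \Sigma^j T'$ has no cells below dimension $-O(hq)$. By (\ref{small}) and Proposition \ref{pairing}, it has at most $p^{O(h^2)}$ cells of dimension at most $N$. By (\ref{cells}), the left side of (\ref{lower}) is therefore at most $$p^{O(h^2)} \sum_{M \leq i \leq N'+O(hq)} \rank \pi_i(\Sigma^\infty Y).$$

For large $N$, every $i$ in this sum satisfies $i \leq 2M-2$ and $N/2 \leq i+j \leq N$. The Freudenthal theorem then gives $\pi_i(\Sigma^\infty Y) \cong \pi_i(Y) \cong \pi_{i+j}(S^n)$. This is a finite $p$-group of rank $t_p(S^n;i+j)$. Hence $$\log_p \Big( \sum_{N/2 \leq i \leq N} t_p(S^n;i) \Big) \geq \binom{h-2g}{3}-O(h^2) = \frac{h^3}{6}-O(h^{5/2}).$$ Since $h = \frac{1}{2}\log_p N+O(1)$, the theorem follows. \end{proof}

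\end{document}
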